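\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Bun}{\op{Bun}}
\newcommand{\Par}{\op{Par}}
\newcommand{\Per}{\op{Per}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\Gr}{\op{Gr}}
\newcommand{\Spd}{\op{Spd}}
\newcommand{\Conv}{\op{Conv}}
\newcommand{\cG}{\check G}
\newcommand{\LG}{{}^LG}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\fM}{\mathfrak M}
\newcommand{\git}{/\!/}

\begin{document}

\title{Local periods and the stack of Langlands parameters of a spherical variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

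\begin{abstract}
Let $X=H\backslash G$ be a spherical variety over a $p$-adic field, with $H$ connected and reductive. We show that the $H$-periods of representations of $G$, and of their Hecke translates on the Fargues--Fontaine curve, are the sections of quasi-coherent sheaves on the stack of Langlands parameters with values in an L-group of $X$. It follows that the functions on this stack act on $C_c^\infty(X)$, which gives a $p$-adic counterpart of Knop's Harish-Chandra homomorphism. It also follows that the periods of an irreducible representation decompose according to the lifts of its Fargues--Scholze parameter, and that multiplicities in a supercuspidal packet are induced from the centralizers of these lifts. The groups need not be split and $X$ need not be wavefront.
\end{abstract}

\subjclass[2020]{Primary 22E50; Secondary 11F70, 14D24, 14M27}

\maketitle

\section{Introduction}

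Let $F$ be a finite extension of $\mathbb Q_p$, let $G$ be a connected reductive group over $F$, and let $H$ be a connected reductive subgroup. We assume that $X=H\backslash G$ is spherical, i.e.\ that over $\bar F$ a Borel subgroup has an open orbit on it. A \emph{period} of a smooth representation $\pi$ of $G(F)$ is an equivariant map
\[\pi\to C^\infty(X(F)).\]
This amounts to an invariant functional for the stabilizer of each $G(F)$-orbit on $X(F)$. A basic example is $\op{GL}_n\times\op{GL}_n\subset\op{GL}_{2n}$, for which every irreducible representation with a Shalika model has a non-zero period (\cite{JR}).

In \cite{S1}, Sakellaridis computed the unramified vector in the Shalika model. He found an alternating sum over the Weyl group of $\op{Sp}_{2n}(\mathbb C)$, connected this with functoriality from $\op{SO}_{2n+1}$, and indicated that other spherical subgroups should behave similarly. In general the role of $\op{Sp}_{2n}$ is played by the dual group $\cG_X\subset\cG$ of Gaitsgory and Nadler (\cite{GN}; see \cite{SV,KS} for its combinatorial version). According to the conjectures of Sakellaridis and Venkatesh \cite{SV}, Prasad \cite{P}, and Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}, harmonic analysis on $X$ is governed by Langlands parameters \emph{with values in} an L-group $\LG_X$.

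The coarsest part of these conjectures says that a representation with a non-zero period has a parameter coming from $\LG_X$. However, the map $r$ from parameters of $X$ to parameters of $G$ is in general not injective, and it does not preserve centralizers. The finer assertions are that the periods of $\pi$ are distributed over a fibre of $r$, and that within an L-packet they are controlled by centralizers in $\cG_X$ (see also \cite{WZ}). These require operators on functions on $X$ which do not come from $G$.

Over the real numbers such operators are provided by Knop's theorem \cite{Kn}. The invariant differential operators on $X$ form the ring of invariants of the little Weyl group, which can be larger than the image of the centre of the enveloping algebra. A $p$-adic analogue for unramified functions was conjectured in \cite{S2} and deduced, under several hypotheses, from the Casselman--Shalika formula of \cite{S3}. For a class of wavefront varieties, multipliers on the whole Schwartz space are constructed in \cite{DHS} by scattering theory, but they are not attached to parameters. For particular pairs, such as unitary periods on $\op{GL}_n$ (\cite{FLO}), the finer assertions have been studied with trace formulas. Recently Takaya and Lin \cite{TL} formulated the period conjecture of \cite{BZSV} on the Fargues--Fontaine curve and drew from it predictions about distinguished representations.

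Our goal is to construct the decomposition over the parameters of $X$ in general, in the framework of Fargues and Scholze \cite{FS}. We attach to $\pi$ a quasi-coherent sheaf on the stack $\Par_X$ of parameters into $\LG_X$, whose sections compute the periods of $\pi$ and of all its Hecke translates (Theorem \ref{main}). We deduce three things:
\begin{enumerate}
\item the functions on $\Par_X$ act on $C_c^\infty(X(F))$, extending the action of the Fargues--Scholze centre of $G$;
\item the periods of an irreducible representation split into summands indexed by the lifts of its parameter to $\LG_X$;
\item for an elliptic parameter, the periods of the members of the packet are induced from the centralizers of these lifts.
\end{enumerate}
We do not compute the sheaves, so we do not prove that every lift occurs. Nor do we say anything about monodromy or boundedness of parameters.

The Casselman--Shalika method studies the translates of a basic function under unramified Hecke operators. For the proof we use its geometric counterpart, the algebra $A$ of morphisms from the Hecke translates of the basic sheaf to the basic sheaf itself. This is the Plancherel algebra of \cite{BZSV}, an instance of the ring objects of \cite{BFN}. Its structure is predicted in \cite{BZSV}, but we need only a small part of that prediction: the spectrum of $A$ retracts equivariantly onto a closed orbit $\cG/\cG_X$. We then let $A$ act on periods, with arbitrary ramification. The compatibility of this action with the Weil group says exactly that the universal parameter fixes a point of $\op{Spec}A$.

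Several ideas are borrowed. The action of the Plancherel algebra on period sheaves appears, for global curves, in \cite{BZSV} and in the work of Liu and Wang \cite{LW}. Commutativity of such algebras is proved by fusion in \cite{BFN,CN}. The passage from Hecke operators to sheaves on a stack of parameters is due to V.~Lafforgue and Zhu \cite{LZ} and to \cite{FS}. Our comparison of mixed and equal characteristic uses Kazhdan's close fields \cite{Ka}; a different comparison, for a single group, is due to Bando \cite{Ba}.

The paper is organized as follows. Section \ref{secprelim} contains the statements. In section \ref{secalgebra} we define the algebra $A$, and in section \ref{secclosed} we determine its closed orbit over $\mathbb C$. In section \ref{secfield} we carry this over to the $p$-adic setting, and in section \ref{secL} we construct the L-group. The action on periods is defined in section \ref{secaction}, and the theorem is proved in section \ref{secfixed}. Section \ref{secconseq} contains the proofs of the corollaries, and section \ref{secgeneral} discusses the scope of the method.

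\section{Preliminaries and statement of the result}\label{secprelim}

Fix a prime $\ell\ne p$, put $\Lambda=\overline{\mathbb Q}_\ell$, and fix an isomorphism $\Lambda\simeq\mathbb C$. Representations and dual groups are taken over $\Lambda$. We write $q$ for the order of the residue field, $W_F$ for the Weil group, and $\nu(\gamma)=|\gamma|^{1/2}$ for $\gamma\in W_F$. Let $F'/F$ be a finite Galois extension which splits $G$ and $H$, let $\Gamma$ be its Galois group, and put $\LG=\cG\rtimes\Gamma$. The image of $\gamma$ in $\Gamma$ is denoted by $\bar\gamma$.

Over $F'$, choose a Borel subgroup $B$ with $HB$ open. Let $P(X)$ be the stabilizer of the open $B$-orbit, $L$ its Levi factor, and $\mathfrak X$ the lattice of weights of rational $B$-eigenfunctions on $X$. It generates a subtorus $\check A_X$ of the dual torus $\check T$, central in $\check L$. By $\cG_X\subset\cG$ we always mean the group of Gaitsgory and Nadler, whose definition is recalled in section \ref{secclosed}. It is connected and reductive, of rank $\dim\check A_X$. For symmetric $X$ it is, by \cite{CN}, the group tabulated in \cite{N}.

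In sections \ref{secclosed} and \ref{secL} we attach to the pair $(G,H)$ a homomorphism and a subgroup
\[\iota:\op{SL}_2\to\cG,\qquad \LG_X\subset\LG .\]
The image of $\iota$ centralizes $\cG_X$. The group $\LG_X$ is an extension of $\Gamma$ by $\cG_X$, and it centralizes the cocharacter $h(t)=\iota(\op{diag}(t,t^{-1}))$. We will see in Proposition \ref{principal} that $\iota$ is conjugate to the principal $\op{SL}_2$ of $\check L$, as expected from \cite{SV}. When $G$ and $H$ are split we take $F'=F$, so that $\LG_X=\cG_X$.

Let $Z$ be the scheme of continuous homomorphisms $W_F\to\LG$ over $\Gamma$. It is a disjoint union of affine schemes of finite type (\cite[VIII.1]{FS}). Let $Z_X$ be the corresponding scheme for $\LG_X$, and put $\Par_G=[Z/\cG]$ and $\Par_X=[Z_X/\cG_X]$. We define
\[r:\Par_X\to\Par_G,\qquad r(\varphi_0)(\gamma)=\varphi_0(\gamma)\,h(\nu(\gamma)).\]
The pull-back of a vector bundle under $r$ is graded by the weights of $h$. A \emph{lift} of a semisimple parameter $\varphi$ is a $\cG_X$-conjugacy class of semisimple parameters $\varphi_0$ with $r(\varphi_0)$ conjugate to $\varphi$.

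Let $\Bun_G$ be the stack of $G$-bundles on the Fargues--Fontaine curve, and let $\mathcal D$ be the category of compact objects of $D_{\rm lis}(\Bun_G,\Lambda)$. We regard a finitely generated smooth representation of $G(F)$ as an object of $\mathcal D$, by extension by zero from the open substack $\Bun_G^1$ of trivial bundles. We use the following result (\cite[IX.2, IX.4, X.1]{FS}).

\begin{theorem*}[Fargues--Scholze]
Perfect complexes on $\Par_G$ act on $\mathcal D$, by $(\mathcal E,\cA)\mapsto\mathcal E*\cA$, and each object is supported on finitely many connected components. The vector bundle defined by a representation $V$ of $\cG$ acts by the Hecke operator $T_V$. If $V$ is a representation of $\LG$, the tautological action of $W_F$ on this bundle induces the natural action of $W_F$ on $T_V$. On an irreducible representation $\pi$, the functions on $\Par_G$ act by evaluation at a semisimple parameter $\varphi_\pi$.
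\end{theorem*}

Let $f:\Bun_H\to\Bun_G$ be the natural map. For $\cA\in\mathcal D$ we define $\Per(\cA)$ to be the homology of $\Bun_H$ with coefficients in $f^*\cA$. This is a graded vector space, the cohomology of the image of $f^*\cA$ under the left adjoint of pull-back from a point (\cite[VII.3, VII.7]{FS}).

An $H$-bundle which induces the trivial $G$-bundle has trivial Newton point. By the description of the semistable locus (\cite[III.4]{FS}), $f^{-1}(\Bun_G^1)$ is therefore the disjoint union of the classifying stacks of the stabilizers $H_x(F)$, for $x\in X(F)/G(F)$. Hence
\begin{equation}\label{per}
\Per^{-i}(\pi)=\bigoplus_{x\in X(F)/G(F)}H_i(H_x(F),\pi).
\end{equation}
In particular the periods of $\pi$ form the dual of $\Per^0(\pi)$.

We can now state the main result.

\begin{theorem}\label{main}
There is a functor $\cA\mapsto\fM(\cA)$ from $\mathcal D$ to graded quasi-coherent sheaves on $\Par_X$, together with graded isomorphisms
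\begin{equation}\label{maineq}
\Per(\mathcal E*\cA)\simeq H^0\big(\Par_X,\ \fM(\cA)\otimes r^*\mathcal E\big)
\end{equation}
which are natural in $\cA$ and in the vector bundle $\mathcal E$ on $\Par_G$.
\end{theorem}

By naturality, $W_F$ acts on $\Per(T_V\cA)$ through the universal parameter of $X$, twisted by $h\circ\nu$. The construction involves one choice, that of a splitting in Proposition \ref{splitting}. There is no choice to make when $\iota$ is trivial.

Write $\mathfrak z_X$ and $\mathfrak z_G$ for the rings of functions on $\Par_X$ and $\Par_G$.

\begin{corollary}\label{centre}
The ring $\mathfrak z_X$ acts on $C_c^\infty(X(F))$ by $G(F)$-endomorphisms. Under the transposed action on $C^\infty(X(F))$, the pull-back of an element of $\mathfrak z_G$ acts as the corresponding element of the Bernstein centre. If $G$ and $H$ are split and $K\subset G(F)$ is hyperspecial, then the ring of class functions on $\cG_X$, mapped to $\mathfrak z_X$ by evaluation at a Frobenius element, acts faithfully on $C_c^\infty(X(F))^K$.
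\end{corollary}

\begin{corollary}\label{lifts}
Let $\pi$ be irreducible. Then $\varphi_\pi$ has finitely many lifts, and
\[\Per(\pi)=\bigoplus_{\varphi_0}\Per(\pi)_{\varphi_0},\]
where $\varphi_0$ runs over the lifts and $\Per(\pi)_{\varphi_0}$ is the generalized eigenspace of $\mathfrak z_X$ for evaluation at $\varphi_0$. In particular, if $\pi$ has a non-zero period then $\varphi_\pi$ has a lift.
\end{corollary}

Suppose next that $G$ is semisimple and that $\varphi=\varphi_\pi$ is elliptic, i.e.\ its centralizer $S_\varphi\subset\cG$ is finite. Then $BS_\varphi$ is a connected component of $\Par_G$ (\cite[X.2]{FS}), so a representation $\rho$ of $S_\varphi$ defines an object $\op{Act}_\rho(\pi)$. It is a sum of shifts of supercuspidal representations of inner forms of $G$. Fargues' conjecture says that, for generic $\pi$ and irreducible $\rho$, it is the member of the L-packet labelled by $\rho$.

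\begin{corollary}\label{packets}
In this situation there are graded representations $\fM_{\varphi_0}$ of the centralizers $S_{\varphi_0}\subset\cG_X$ of the lifts of $\varphi$ such that, for all $\rho$,
\[\Per(\op{Act}_\rho(\pi))\simeq\bigoplus_{\varphi_0}(\fM_{\varphi_0}\otimes\rho)^{S_{\varphi_0}}.\]
\end{corollary}

This is the shape of the multiplicity formulas conjectured in \cite{P,WZ}. For example, let $H$ be the image of $\op{GL}_n\times\op{GL}_n$ in $\op{PGL}_{2n}$, so that $\cG_X=\op{Sp}_{2n}$ and $\iota$ is trivial. An irreducible symplectic $\varphi$ has one lift, with $S_\varphi=\mu_{2n}$ and $S_{\varphi_0}=\mu_2$. Thus $\Per(\op{Act}_\rho(\pi))$ does not change when the character $\rho$ is multiplied by a square. This compares linear periods on different inner forms, as was done for Shalika periods in \cite{BW} by a trace formula.

\section{The Plancherel algebra}\label{secalgebra}

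We will work with affine Grassmannians in two settings:
\begin{enumerate}
\item[(I)] the $B_{\rm dR}^+$-Grassmannians of \cite[Ch.~VI]{FS} over $\Spd C$, where $C$ is the completion of $\bar F$;
\item[(II)] the usual Grassmannians over $\mathbb C$, for a fixed embedding $\bar F\subset\mathbb C$.
\end{enumerate}
In setting (I), groups of morphisms are formed with integral $\ell$-adic coefficients and then tensored with $\Lambda$.

In either setting, let $\mathcal H_G=L^+G\backslash LG/L^+G$ be the local Hecke stack. It has two projections $p_1,p_2$ to the classifying stack $\mathbf B_G$ of $L^+G$, and $\Gr_G$ is the fibre of $p_2$. The geometric Satake equivalence (\cite{MV}, \cite[Ch.~VI]{FS}) attaches to a representation $V$ of $\cG$ a sheaf $S_V$ on $\mathcal H_G$ with $H^*(\Gr_G,S_V)=V$. The grading is given by the cocharacter $2\rho_G$, the sum of the positive roots of $G$.

We suppress the Koszul signs attached to classes of odd degree. They are accounted for by the usual modification of the commutativity constraint, and by the fact that a map which is multiplicative up to $(-1)^{kl}$ in degrees $k,l$ becomes multiplicative after rescaling degree $k$ by $(-1)^{k(k-1)/2}$.

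Let $i:\mathcal H_H\to\mathcal H_G$ be the natural map. Consider the following functor and complex on $\mathbf B_H$:
\[\Phi_V(\mathcal G)=p_{2*}(p_1^*\mathcal G\otimes i^*S_V),\qquad \mathcal B_V=\Phi_V(\Lambda).\]
The stalk of $\mathcal B_V$ is the cohomology of $\Gr_H$ with coefficients in $i^*S_V$. Let $\mathcal C_V$ be the pull-back of $p_{2*}S_V$ from $\mathbf B_G$ to $\mathbf B_H$, and put
\[A_V=\bigoplus_k\Hom(\mathcal B_V,\Lambda[k]),\qquad D_V=\bigoplus_k\Hom(\mathcal C_V,\Lambda[k]).\]
Restriction from $\Gr_G$ to $\Gr_H$, followed by passage to stalks, gives maps
\begin{equation}\label{maps}
A_V\to D_V\to V^*.
\end{equation}
We denote their composite by $a\mapsto\bar a$.

A chain of two modifications of $H$-bundles induces a chain of modifications of $G$-bundles. Restriction therefore gives a coassociative map $\Phi_{V\otimes W}\to\Phi_V\Phi_W$. The product of $a\in A_V^k$ and $b\in A_W^l$ is defined as the composite
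\begin{equation}\label{product}
ab:\ \mathcal B_{V\otimes W}\longrightarrow\Phi_V(\mathcal B_W)\xrightarrow{\ \Phi_V(b)\ }\mathcal B_V[l]\xrightarrow{\ a\ }\Lambda[k+l].
\end{equation}
Thus $A=\bigoplus_{V\text{ irreducible}}A_V\otimes V$ is a graded algebra on which $\cG$ acts, and $A_V=\Hom_{\cG}(V,A)$. Its ring of invariants is $R=H^*(\mathbf B_H)$. We write $R_+$ for the part of $R$ of positive degree.

\begin{lemma}\label{fusion}
In both settings $\overline{ab}=\bar a\otimes\bar b$. Hence \eqref{maps} defines a homomorphism of $\cG$-algebras $A\to\Lambda[\cG]$. In setting {\rm(II)}, $ab$ and $ba$ have the same image in $D_{V\otimes W}$.
\end{lemma}

\begin{proof}
Let the two modifications take place at two moving points. The base is $\Spd C\times\Spd C$ in setting (I), and $\mathbb A^2$ in setting (II), where the coordinate identifies the formal discs. The recipe \eqref{product} makes sense over this base. It gives a morphism $\mathcal C_{V,W}\to\Lambda[k+l]$, where $\mathcal C_{V,W}$ is the direct image of the fusion product of $S_V$ and $S_W$.

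The cohomology sheaves of $\mathcal C_{V,W}$ are constant with fibre $V\otimes W$; this is how the tensor structure on the fibre functor is defined. Where the points are distinct, our morphism induces $\bar a\otimes\bar b$, by the K\"unneth formula. On the diagonal it induces $\overline{ab}$. The base is connected, so the two agree.

In setting (II) the construction is equivariant for the constant group $H$, and $\mathcal C_{V,W}$ is constant along $\mathbb A^2$ as an equivariant complex. So the class of the morphism in $D_{V\otimes W}$ is the same at all points of $\mathbb A^2$. Away from the diagonal it does not depend on the order of the two modifications.
\end{proof}

\begin{lemma}\label{parity}
In setting {\rm(II)}, $\mathcal B_V$ and $\mathcal C_V$ are sums of shifts of the constant sheaf, the map $A_V\to D_V$ is injective, and $A$ is commutative.
\end{lemma}

\begin{proof}
We may take $V$ irreducible. Then the cohomology sheaves of $S_V$ lie in degrees of one parity. They are constant along the orbits of $L^+G$ and of $L^+H$, which are affine bundles over flag varieties. Hence the stalks of $\mathcal B_V$ and $\mathcal C_V$ lie in one parity. Since $R$ is even, both complexes split.

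It follows that $A_V$ and $D_V$ are the $R$-duals of the free modules $H^*_H(\Gr_H,i^*S_V)$ and $H^*_H(\Gr_G,S_V)$. For injectivity we must show that the restriction map between these has torsion cokernel. Let $T_H$ be a maximal torus of $H$, and let $M$ be its centralizer in $G$. By the localization theorem it suffices to prove the surjectivity of
\[H^*_{T_H}(\Gr_M,S_V)\to\bigoplus_{\mu\in X_*(T_H)}H^*_{T_H}(\{t^\mu\},S_V).\]
Each $t^\mu$ is a closed $L^+M$-orbit. The complement of these points is again a union of $L^+M$-orbits. Its equivariant cohomology with compact supports and coefficients in $S_V$ therefore lies in the same single parity, and the connecting map vanishes.

Commutativity now follows from Lemma \ref{fusion}.
\end{proof}

\section{The closed orbit}\label{secclosed}

This section takes place in setting (II). We first recall the construction of \cite{GN}, in the case of an affine homogeneous variety with connected stabilizer.

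Let $\Sigma$ be a smooth projective complex curve. Let $\mathcal Q$ be the ind-stack which classifies a point $x\in\Sigma$, a $G$-bundle on $\Sigma$, and a reduction of this bundle to $H$ on $\Sigma-x$. It contains $\Sigma\times\Bun_H(\Sigma)$ as a closed substack, whose constant perverse sheaf we call $\delta$. Hecke operators $T_V$ act at the point $x$. The complex $T_V\delta$ is the direct image of a semisimple perverse sheaf under a projective morphism, so the decomposition theorem and the relative hard Lefschetz theorem (\cite{BBD}) apply to it. Put
\[\Conv(V)=\bigoplus_k{}^pH^k(T_V\delta).\]
This sheaf is equivariant for the generic Hecke correspondences, which modify the $H$-bundle away from $x$. Let $\mathbf Q$ be the category of subquotients of the $\Conv(V)$ among such equivariant perverse sheaves.

The category $\mathbf Q$ has a fusion product, which on convolutions is described as follows. On the version of $\mathcal Q$ with two poles, consider the sum of the perverse cohomology sheaves of $\delta$ acted on by $V$ at one pole and by $W$ at the other. Away from the diagonal it is locally the external product of $\Conv(V)$ and $\Conv(W)$, and on the diagonal it is $\Conv(V\otimes W)$. Morphisms are fused by extending their external product across the diagonal.

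\begin{theorem*}[Gaitsgory--Nadler]
The category $\mathbf Q$ is a semisimple tensor category with simple unit $\delta$, and $\Conv$ is a tensor functor. There is a connected reductive subgroup $\cG_X\subset\cG$ and a tensor equivalence $\mathbf Q\simeq\op{Rep}(\cG_X)$ under which $\Conv$ becomes restriction.
\end{theorem*}

The objects of $\mathbf Q$ are sums of intersection complexes which dominate $\Sigma$. We may therefore confine the poles to an open subset of $\Sigma$ with a coordinate.

By proper base change, the restriction of $T_V\delta$ to $\Sigma\times\Bun_H(\Sigma)$ is the tensor product of $\delta$ with the pull-back of $\mathcal B_V$. So $a\in A_V^k$ defines a morphism $a_\delta:T_V\delta\to\delta[k]$, and on perverse cohomology a morphism
\[\psi(a):\Conv(V)\to{}^pH^{-k}(T_V\delta)\to\delta .\]
It depends only on the bundles near $x$, so it commutes with the generic Hecke correspondences. We obtain a map
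\[\psi:A_V\to\Hom_{\mathbf Q}(\Conv(V),\delta)=\Hom_{\cG_X}(V,\Lambda)=\Hom_{\cG}(V,\Lambda[\cG/\cG_X]).\]

\begin{proposition}\label{closed}
The maps $\psi$ define a surjective homomorphism of $\cG$-algebras $A\to\Lambda[\cG/\cG_X]$, which kills $R_+$.
\end{proposition}

\begin{proof}
Perform the construction \eqref{product} with two moving poles. Away from the diagonal the resulting morphism is locally the external product of $a_\delta$ and $b_\delta$, and on the diagonal it is $(ab)_\delta$. Taking perverse cohomology, we see that $\psi(ab)$ is the fusion of $\psi(a)$ and $\psi(b)$. The ideal $R_+$ is killed because $\delta$ is perverse.

For surjectivity, let $m:{}^pH^{-k}(T_V\delta)\to\delta$ be a morphism in $\mathbf Q$. By the decomposition theorem it is induced by some $\tilde m:T_V\delta\to\delta[k]$. Fix a point $z$ in the support of $\delta$. The stalk of $\tilde m$ at $z$ is a functional on the stalk of $\mathcal B_V$. Since $\mathcal B_V$ splits, this functional is the stalk of some $a\in A_V^k$.

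Suppose that $\psi(a)\ne m$. As $\mathbf Q$ is semisimple and $\delta$ is simple, $\psi(a)-m$ has a right inverse. By the decomposition theorem again, this inverse is induced by some $s:\delta[k]\to T_V\delta$. Then $(a_\delta-\tilde m)\circ s$ is the identity of $\delta[k]$. But its stalk at $z$ is zero, a contradiction.
\end{proof}

\begin{proposition}\label{sltwo}
There is a homomorphism $\iota:\op{SL}_2\to\cG$, centralizing $\cG_X$, such that the weights of $h(t)=\iota(\op{diag}(t,t^{-1}))$ on $V=\Conv(V)$ are the perverse degrees. In particular, $\psi$ is a graded map when $\Lambda[\cG/\cG_X]$ is graded by right translation through $h^{\pm1}$, for the appropriate sign.
\end{proposition}

\begin{proof}
The perverse degree is additive under fusion. It is therefore given by a cocharacter $h$ of the group of tensor automorphisms of $\Conv$, which is the centralizer of $\cG_X$.

Let $c$ be the first Chern class of the determinant line bundle of the adjoint representation on $\mathcal H_G$, with the sign which makes it ample along $p_2$. It is additive in chains of modifications. Hence it acts on $\Conv$ as a derivation of degree $2$, that is, as an element $e$ of the Lie algebra of the centralizer.

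By the relative hard Lefschetz theorem, $e^k$ maps the weight space of $h$ of weight $-k$ isomorphically onto that of weight $k$, in every $V$. So on every $V$ there is a unique operator completing $(e,h)$ to an $\mathfrak{sl}_2$-triple. By uniqueness it is natural in $V$, compatible with tensor products, and commutes with $\cG_X$. It therefore lies in the Lie algebra of the centralizer.

For the last assertion, note that $\psi(A_V^k)$ consists of functionals on the weight space of weight $-k$.
\end{proof}

If $\iota$ is trivial, then $T_V\delta$ is perverse. The map $a\mapsto a_\delta$ is injective, as one sees by restricting to the classifying stack of the trivial $H$-bundle. It follows that
\begin{equation}\label{tempered}
A^k=0\text{ for }k<0\quad\text{and}\quad\psi:A^0\simeq\Lambda[\cG/\cG_X],\qquad\text{if $\iota$ is trivial}.
\end{equation}

\section{Independence of the field}\label{secfield}

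The decomposition theorem is not available in setting (I), so we transport the preceding results by specialization. The definitions of $A_V$ and $D_V$ apply to any sheaf $S$ in the Satake category, and we write $A_S$, $D_S$ accordingly.

\begin{lemma}\label{comparison}
Fix a finite set of dominant coweights $\lambda$ and an integer $N$. Let $S,S'$ range over the convolution products of at most $N$ of the sheaves $\op{IC}_\lambda$. Then the spaces $\Hom(S,S')$ and the graded spaces $H^*(\Gr_G,S)$, $A_S$ and $D_S$ can be identified in settings {\rm(I)} and {\rm(II)}, simultaneously for the pairs $(G,H)$ and $(G,G)$. The identifications respect composition and convolution of morphisms, functoriality in $S$, the products \eqref{product} and the maps \eqref{maps}.
\end{lemma}

\begin{proof}
Over some finite extension $F_0$ of $F'$, the inclusion $H\to G$ extends to a homomorphism of split reductive group schemes over the ring of integers. This is a standard consequence of \cite{BT}. Indeed, the integral points of a Chevalley model of $H$ over the maximal unramified extension fix the barycentre of a Galois-stable facet in the building of $G$. So this model maps to the corresponding parahoric model, and the barycentre becomes hyperspecial after a ramified extension. In every fibre the map on cocharacters is injective, so $i^*$ preserves boundedness of supports. We now join the two settings in three steps.

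\emph{Step 1.} Let $F_1$ be any finite extension of $F_0$. The stacks of setting (I) do not change if we regard the groups as defined over $F_1$. They then extend over $\Spd\mathcal O_C$, and the special fibres are the Hecke stacks built from the ramified Witt vectors of $F_1$. By \cite[VI.6.7]{FS}, restriction to either fibre is an equivalence on universally locally acyclic complexes with bounded support.

By \cite[VI.6.5]{FS}, such complexes are characterized by being locally constant and perfect along the sections defined by cocharacters. So this class is preserved by $i^*$. It is also preserved by convolution and by $p_{2*}$, and these operations commute with restriction to the fibres. Hence all our data agree with the corresponding data for the Witt vector Grassmannians over $\overline{\mathbb F}_p$.

\emph{Step 2.} Take $F_1$ with large ramification index $e$ over $F_0$, and let $\varpi$ be a uniformizer. For a perfect $\overline{\mathbb F}_p$-algebra $k$, the ramified Witt vectors of $k$ modulo $\varpi^e$ form the ring $k[t]/t^e$. Over this ring our group schemes, and the homomorphism between them, are constant.

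Our data involve only bounded parts of the two loop groups, taken modulo congruence subgroups of bounded level. By means of a faithful representation, such a part is a closed subset of the space of pairs consisting of a lattice at bounded distance from the standard one and a basis of it modulo a bounded power of $\varpi$. For large $e$ this space depends only on the truncated ring, and so does multiplication of matrices, to the precision required. The closed subset is a finite union of double cosets of points $\mu(\varpi)$ under the truncated arc group. The map $i$ is determined on these double cosets by equivariance.

Hence the perfect schemes, group actions and maps in question coincide with those for $\overline{\mathbb F}_p[[t]]$, as in \cite{Ka}. Perfection does not affect \'etale sheaves.

\emph{Step 3.} The power series Grassmannians of the two groups form families over the strict henselization of the ring of integers of $F_0$. The two statements quoted in Step 1 hold for these families by the same proof, since the Schubert varieties have resolutions which are iterated $\mathbb P^1$-bundles over the base. We may thus pass from the special fibre to the geometric generic fibre, and from there to $\mathbb C$.
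\end{proof}

In either setting, let $I$ be the sum of all proper $\cG$-stable ideals of $A$ which contain $R_+$. Each of them has invariants $R_+$. Since taking invariants is exact, so does $I$, which is therefore proper.

\begin{proposition}\label{transfer}
In setting {\rm(I)}, the maps $A_V\to D_V$ are injective, $A$ is commutative, and $A/I\simeq\Lambda[\cG/\cG_X]$ as graded $\cG$-algebras.
\end{proposition}

\begin{proof}
Injectivity follows from Lemmas \ref{parity} and \ref{comparison}.

For the pair $(G,G)$ the map $A_V\to V^*$ is surjective, by the same two lemmas. By Lemma \ref{fusion}, the tensor structure on the fibre functor is then determined by the product for this pair. So the identifications of Lemma \ref{comparison} respect it. The commutativity constraint is the unique morphism which induces the flip on cohomology, so it is respected too. Hence $A$ is commutative.

Let $E_V\subset V^*$ be the image of $A_V$, and let $\bar A\subset\Lambda[\cG]$ be the image of $A$. We compare these in the two settings. Let $V_0$ be a finite sum of distinct irreducible representations $V_\lambda$, self-dual and with highest weights generating the dominant cone. For $N$ large, $\cG$ is the subgroup of $\op{GL}(V_0)$ which commutes with all $\cG$-maps between tensor powers of $V_0$ of order at most $N$.

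Lemma \ref{comparison} provides a graded automorphism $\theta$ of $V_0$ which preserves each $V_\lambda$, preserves these spaces of maps, and matches the subspaces $E_{V_\lambda}$ of the two settings. So $\theta$ normalizes $\cG$. The induced automorphism of $\cG$ fixes the class of each $V_\lambda$, hence is inner. Thus $\theta$ is the product of an element $t\in\cG$ and a scalar on each $V_\lambda$. Since $t$ commutes with the regular cocharacter $2\rho_G$, it lies in $\check T$.

For any finite set of $\lambda$, the elements of $\check T$ which match the two subspaces $E_{V_\lambda}$ therefore form a non-empty closed set. As $\check T$ is Noetherian, one element works for all $\lambda$. Translation by it identifies the two algebras $\bar A$, as graded $\cG$-algebras.

The kernel of $A\to\bar A$ is a proper stable ideal containing $R_+$. So in both settings $A/I$ is the quotient of $\bar A$ by its largest proper stable ideal. In setting (II) we have $I=\ker\psi$ by Proposition \ref{closed}, because $\Lambda[\cG/\cG_X]$ has no non-trivial stable ideals.
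\end{proof}

\section{The L-group}\label{secL}

From now on we are in setting (I). The group $W_F$ acts on $\Spd C$ over the space $\op{Div}^1$ of degree one divisors on the Fargues--Fontaine curve. If $V$ is a representation of $\LG$, then $S_V$ descends to $\op{Div}^1$. So $W_F$ acts on $A_V$, compatibly with products.

Conjugation by $\gamma\in W_F$ acts on morphisms of Satake sheaves as $\bar\gamma$ acts on $\cG$-maps (\cite[VI.11]{FS}). Moreover, every representation of $\cG$ is a summand of a representation of $\LG$. Hence there is a unique action of $W_F$ on the algebra $A$ for which the action on
\[A_{V^*}=(A\otimes V)^{\cG}\]
is the diagonal one. It normalizes the action of $\cG$ in the way prescribed by $\LG$.

The normalization of $S_V$ by $q^{1/2}$ is such that $W_{F'}$ acts on $H^m(\Gr_G,S_V)$ by $\nu^{\epsilon m}$. Here $\epsilon=\pm1$ depends only on conventions.

\begin{lemma}\label{tate}
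The group $W_{F'}$ acts on $A^k$ by the character $\nu^{\epsilon k}$.
\end{lemma}

\begin{proof}
We may take $F=F'$ and $V$ irreducible. Choose a split maximal torus $T_H$ of $H$ and a Borel subgroup of $G$ containing it. By Proposition \ref{transfer}, $A_V$ embeds into $D_V$, and hence into the dual of the free module $H^*_{T_H}(\Gr_G,S_V)$ over $H^*_{T_H}({\rm pt})$. The latter ring is generated by Chern classes, on which $W_F$ acts by $\nu^{2\epsilon}$. So it suffices to lift each $H^m(\Gr_G,S_V)$ to a $W_F$-stable subspace of equivariant cohomology.

Stratify $\Gr_G$ by semi-infinite orbits. The orbit of $\mu$ contributes to cohomology with compact supports a free module generated by the weight space $V_\mu$, in degree $\langle2\rho_G,\mu\rangle$ (\cite[VI.7]{FS}). These degrees have one parity. Hence the compactly supported equivariant cohomology of the open union of the orbits with $\langle2\rho_G,\mu\rangle\ge m$ injects into $H^*_{T_H}(\Gr_G,S_V)$. Its part of degree $m$ is the required lift.
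\end{proof}

Let $t\in\Gm$ act on $A^k$ by $t^{\epsilon k}$. By the lemma, the reductive group
\[\tilde G=\LG\times\Gm\]
acts on $A$, in such a way that $\gamma\in W_F$ acts as $\tilde\gamma=(\bar\gamma,\nu(\gamma))$. The ideal $I$ is stable under $\tilde G$, by its definition. So $\tilde G$ acts on $\op{Spec}(A/I)=\cG/\cG_X$.

\emph{We define $\LG_X$ to be the stabilizer in $\LG$ of the base point $y_0$ of $\cG/\cG_X$.} It is an extension of $\Gamma$ by $\cG_X$, since $\cG$ acts transitively. Conjugating $\iota$ by its own Weyl element if necessary, we may assume by Proposition \ref{sltwo} that $(h(t),t)$ fixes $y_0$.

\begin{proposition}\label{splitting}
The group $\LG_X$ centralizes $h$, and the stabilizer of $y_0$ in $\tilde G$ is $\LG_X\cdot\{(h(t),t)\}$. The map $A\to A/I$ has a $\tilde G$-equivariant section
\[\sigma:\Lambda[\cG/\cG_X]\to A\]
which is a homomorphism of algebras.
\end{proposition}

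\begin{proof}
The description of the stabilizer is immediate. If $m\in\LG_X$, then $(mh(t)m^{-1},t)$ also fixes $y_0$, so $mh(t)m^{-1}h(t)^{-1}\in\cG_X$. This element lies in the derived group of the connected centralizer of $\cG_X$, which meets $\cG_X$ in a finite group. As $\Gm$ is connected, the element is trivial.

Choose a finitely generated $\tilde G$-stable subalgebra $A'\subset A$ which surjects onto $A/I$. Its $\tilde G$-invariants are the constants, since they lie in $R^0$. So, after an equivariant closed embedding into a representation of $\tilde G$, the variety $\op{Spec}A'_{\rm red}$ lies in one fibre of the quotient map. By Luna's slice theorem \cite{Lu}, this fibre retracts equivariantly onto its unique closed orbit, which is $\op{Spec}(A/I)$.

This gives a section with values in $A'_{\rm red}$. It lifts equivariantly to $A'$, because $\cG/\cG_X$ is smooth and affine and $\tilde G$ is reductive.
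\end{proof}

We fix $\sigma$. If $\iota$ is trivial, then \eqref{tempered} and Lemma \ref{comparison} show that $A^0\to A/I$ is bijective, so $\sigma$ is unique.

\section{The action on periods}\label{secaction}

\begin{proposition}\label{action}
An element $a\in A_V^k$ defines a map of degree $k$
\[a_*:\Per(\cA)\to\Per(T_{V^*}\cA),\]
which is linear in $a$ and natural in $\cA$ and $V$. The unit of $A$ acts as the identity, and $(ab)_*=b_*\circ a_*$. If $V$ is a representation of $\LG$ and $\gamma\in W_F$, then
\begin{equation}\label{equivariance}
\gamma\circ a_*=(\gamma a)_*,
\end{equation}
where on the left $\gamma$ acts through its action on $T_{V^*}$.
\end{proposition}

\begin{proof}
We use the following facts about solid sheaves (\cite[VII.2--VII.4]{FS}). Pull-back along any map $g$ has a left adjoint $g_\natural$, which satisfies base change and the projection formula. For the sheaves considered here, the solid dual $\mathcal S\mapsto\mathcal S^\vee$ commutes with pull-back and tensor product, and turns proper direct image into $g_\natural$. Finally, homology is unchanged by taking the product with $\Spd C$, so we may work over $\Spd C$.

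Let $\op{Hk}_G$ and $\op{Hk}_H$ be the global Hecke stacks. We write $p_1,p_2$ for their projections, and we omit from the notation the pull-back of sheaves from the local Hecke stacks. By the definition of Hecke operators in \cite[IX.2]{FS} and the description of duals in the Satake category (\cite[VI.8]{FS}), we may label the projections so that
\[T_{V^*}\cA=p_{1\natural}(p_2^*\cA\otimes S_V^\vee).\]
By base change, $\Per(T_{V^*}\cA)$ is the homology of
\[\mathcal Y=\Bun_H\times_{\Bun_G,\,p_1}\op{Hk}_G\]
with coefficients in $p_2^*\cA\otimes S_V^\vee$.

The stack $\op{Hk}_H$ maps to $\mathcal Y$. Its homology with the pulled back coefficients can be computed by projecting along $p_2$. By the projection formula and base change, it is the homology of $\Bun_H$ with coefficients in $f^*\cA\otimes\mathcal B_V^\vee$. The dual of $a$ is a morphism $\Lambda\to\mathcal B_V^\vee[k]$, and we define $a_*$ as the composite
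\[\Per(\cA)\xrightarrow{\ a^\vee\ }H_*(\Bun_H,f^*\cA\otimes\mathcal B_V^\vee)\longrightarrow\Per(T_{V^*}\cA).\]
It is clearly linear and natural, and it is the identity for $a=1$.

To compute $b_*\circ a_*$, consider chains of modifications $E_0\dashrightarrow E_1\dashrightarrow E_2$, with $S_W$ on the first step, $S_V$ on the second, and $\cA$ evaluated at $E_2$. The map $b_*\circ a_*$ first applies $a^\vee$ over $E_2$ and $b^\vee$ over $E_1$, which produces a class on the stack of chains of $H$-bundles. This operation is dual to the last two arrows of \eqref{product}. The class is then pushed forward to the stack of chains of $G$-bundles in which only $E_0$ has a reduction to $H$.

This push-forward factors through the stack of chains in which $E_0\dashrightarrow E_2$ is a modification of $H$-bundles, while $E_1$ is only a $G$-bundle. The first of the two resulting maps is dual to the first arrow of \eqref{product}. The second is the push-forward along $\op{Hk}_H\to\mathcal Y$ for $V\otimes W$. Hence $b_*\circ a_*=(ab)_*$.

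If $V$ is a representation of $\LG$, then all stacks, maps and sheaves used above are pulled back from $\op{Div}^1$; only the class $a$ is not. The actions of $W_F$ on $T_{V^*}\cA$ and on $A_V$ are both given by the descent datum for $\Spd C\to\op{Div}^1$, and the resulting action on $\Per(\cA)$ is trivial. So \eqref{equivariance} follows by transport of structure.
\end{proof}

\section{The fixed point equation}\label{secfixed}

We now prove Theorem \ref{main}. Let $\cA\in\mathcal D$, and let $Z'\subset Z$ be a finite union of connected components on which $\cA$ is supported. It is an affine scheme. Put
\[\cM=\bigoplus_{V\text{ irreducible}}\Per(T_V\cA)\otimes V^*.\]
This is a graded representation of $\cG$, with $(\cM\otimes V)^{\cG}=\Per(T_V\cA)$ for all $V$.

The morphisms from $V$ to $W$, viewed as vector bundles on $[Z'/\cG]$, form the space $(\Lambda[Z']\otimes V^*\otimes W)^{\cG}$. They map $T_V\cA$ to $T_W\cA$. This makes $\cM$ an equivariant $\Lambda[Z']$-module. Every vector bundle $\mathcal E$ on $[Z'/\cG]$ is a summand of some $V$, so
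\begin{equation}\label{onG}
\Per(\mathcal E*\cA)=(\cM\otimes_{\Lambda[Z']}\mathcal E)^{\cG}.
\end{equation}

Next let $a\in A_{V^*}=(A\otimes V)^{\cG}$. Applying Proposition \ref{action} to the objects $T_W\cA$ gives maps
\[(\cM\otimes W)^{\cG}\to(\cM\otimes V\otimes W)^{\cG}\]
which are natural in $W$. They amount to one equivariant map $\cM\to\cM\otimes V$. Write $a=\sum_j a_j\otimes v_j$ in a basis of $V$, and let $a_j$ act on $\cM$ by the $j$-th component of this map. By Proposition \ref{action} and the commutativity of $A$, this makes $\cM$ a graded equivariant $A$-module.

The actions of $A$ and $\Lambda[Z']$ commute. Indeed, $a_*$ is natural with respect to all morphisms $T_W\cA\to T_{W'}\cA$, in particular those coming from morphisms of vector bundles.

Let $\mathcal R$ be the image of $A\otimes\Lambda[Z']$ in $\op{End}(\cM)$. It is a commutative ring, and we have tautological points
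\[y\in(\op{Spec}A)(\mathcal R),\qquad\varphi\in Z'(\mathcal R).\]

\begin{proposition}\label{fixed}
For every $\gamma\in W_F$, the element $(\varphi(\gamma),\nu(\gamma))\in\tilde G(\mathcal R)$ fixes $y$.
\end{proposition}

\begin{proof}
Let $V$ be a representation of $\LG$. We regard $a\in(A\otimes V)^{\cG}$ as a $\cG$-equivariant map from $\op{Spec}A$ to $V$. The map $\cM\to\cM\otimes V$ attached to it is multiplication by $a(y)\in\mathcal R\otimes V$. By section \ref{secL}, $\gamma a$ is the map $y\mapsto\bar\gamma\cdot a(\tilde\gamma^{-1}y)$. On the other hand, $\gamma$ acts on $T_V$ by the automorphism $\varphi(\gamma)$ of the vector bundle $V$. So \eqref{equivariance}, applied to all the objects $T_W\cA$, reads
\[\varphi(\gamma)\cdot a(y)=\bar\gamma\cdot a(\tilde\gamma^{-1}y).\]
Write $\varphi(\gamma)=\bar\gamma g$ with $g\in\cG(\mathcal R)$. Since $a$ is equivariant, we get $a(gy)=a(\tilde\gamma^{-1}y)$. The components of such maps $a$ span $A$. Hence $gy=\tilde\gamma^{-1}y$, which is the assertion.
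\end{proof}

Let $\op{Fix}\subset\cG/\cG_X\times Z'$ be the closed subscheme of pairs $(y,\varphi)$ such that $(\varphi(\gamma),\nu(\gamma))$ fixes $y$ for all $\gamma$. The section $\sigma$ is $\tilde G$-equivariant. So, by Proposition \ref{fixed}, it makes $\cM$ a $\cG\times\Gm$-equivariant quasi-coherent sheaf on $\op{Fix}$.

By Proposition \ref{splitting}, the fibre of $\op{Fix}$ over $y_0$ consists of the $\varphi$ with
\[\varphi(\gamma)\in\LG_X\cdot h(\nu(\gamma))\quad\text{for all }\gamma .\]
As $h$ centralizes $\LG_X$, these are the parameters $r(\varphi_0)$, where $\varphi_0$ lies in the open and closed subscheme $Z'_X=r^{-1}(Z')$ of $Z_X$. Therefore
\[\op{Fix}=\cG\times^{\cG_X}Z'_X.\]
The stabilizer of $y_0$ in $\cG\times\Gm$ is $\cG_X\times\Gm$, where $\Gm$ is embedded by $t\mapsto(h(t),t)$ and acts trivially on $Z'_X$.

We define $\fM(\cA)$ to be the restriction of $\cM$ to the fibre over $y_0$. It is a graded $\cG_X$-equivariant sheaf on $Z'_X$, which we extend by zero to $\Par_X$. It does not depend on $Z'$ and is functorial in $\cA$. Restriction to this fibre is an equivalence between equivariant sheaves on $\op{Fix}$ and on $Z'_X$. So the right side of \eqref{onG} equals
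\[(\fM(\cA)\otimes r^*\mathcal E)^{\cG_X},\]
where the grading combines that of $\fM(\cA)$ with the weights of $h$ on $r^*\mathcal E$. This is \eqref{maineq}, and Theorem \ref{main} is proved.

\section{Consequences}\label{secconseq}

Taking $\mathcal E$ trivial in \eqref{maineq}, we see that $\mathfrak z_X$ acts on $\Per(\cA)$, preserving degrees and functorially in $\cA$. By naturality in $\mathcal E$, the pull-back of an element of $\mathfrak z_G$ acts as that element does on $\cA$.

\begin{proof}[Proof of Corollary \ref{lifts}]
A finite union $Z'$ of components of $Z$ is a closed subscheme of $(\LG)^n$ for some $n$, by evaluation at finitely many elements of $W_F$ (\cite[VIII.1]{FS}). The map $r$ identifies $Z'_X$ with a closed subscheme of $M^n$, where $M$ is the reductive group $\LG_X\cdot h(\Gm)$. For a reductive subgroup $M\subset\LG$, the map $M^n\git M\to(\LG)^n\git\LG$ is finite (\cite{V,Ma}). Since $h(\Gm)$ is central in $M$ and $\Gamma$ is finite, it follows that
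\[Z'_X\git\cG_X\to Z'\git\cG\]
is finite.

The ring $\mathfrak z_G$ acts on $\Per(\pi)$ by evaluation at $\varphi_\pi$. So $\Per(\pi)$ is a module over the finite-dimensional algebra of functions on the fibre over $\varphi_\pi$, and it decomposes according to the points of this fibre. These points are closed orbits, that is, classes of semisimple parameters $\varphi_0$. For such a parameter $r(\varphi_0)$ is again semisimple, because $h$ commutes with $\varphi_0$. It has the same invariants as $\varphi_\pi$, so it is conjugate to $\varphi_\pi$. Thus the points of the fibre are exactly the lifts.
\end{proof}

\begin{proof}[Proof of Corollary \ref{packets}]
The preimage of $BS_\varphi$ in $\Par_X$ is the quotient by $S_\varphi$ of the fixed scheme of $(\varphi,\nu)$ on $\cG/\cG_X$. If this is non-empty, then a conjugate of $h(\Gm)$ lies in the finite group $S_\varphi$, so $\iota$ is trivial.

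The Zariski closure of the image of $\varphi$ is reductive. Hence the tangent space to the fixed scheme at any point is a quotient of the Lie algebra of $S_\varphi$, which is zero. So the fixed scheme is finite and reduced, and the preimage of $BS_\varphi$ is the disjoint union of the $BS_{\varphi_0}$. Let $\fM_{\varphi_0}$ be the restriction of $\fM(\pi)$ to $BS_{\varphi_0}$, and apply \eqref{maineq} to the vector bundle defined by $\rho$.
\end{proof}

We can now identify $\iota$, by testing Corollary \ref{lifts} on unramified representations.

\begin{proposition}\label{principal}
The homomorphism $\iota$ is conjugate to the principal $\op{SL}_2$ of $\check L$.
\end{proposition}

\begin{proof}
Since $\iota$ was defined over $\mathbb C$, we may assume that $G$ and $H$ are split. Let $f_1,\dots,f_d$ be regular $B$-eigenfunctions on $X$ whose weights span $\mathfrak X\otimes\mathbb Q$. They are eigenfunctions for $P(X)$. For real $s_j>0$, the function $\prod_j|f_j|^{s_j}$ on $G(F)$ is continuous, non-negative and left $H(F)$-invariant, and on the right it transforms by an unramified character of $P(X)$. Integration against it over $G(F)/P(X)(F)$ is an $H(F)$-invariant functional on a representation $\pi_s$, induced from an unramified character of $P(X)$. This functional is non-zero on the spherical vector.

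The variety $X$ has an invariant volume form, because $H$ is connected and reductive. By the local structure theorem \cite{BLV}, it follows that the determinant of $P(X)$ on its unipotent radical lies in $\mathfrak X$. The correspondence of \cite{FS} is compatible with class field theory and parabolic induction (\cite[IX.6, IX.7]{FS}). So the subquotients of $\pi_s$ have an unramified parameter with Frobenius class $t_s\cdot2\rho_L(q^{1/2})$, where the elements $t_s$ form a Zariski dense subset of $\check A_X$.

Conjugate so that $h$ and a maximal torus $S$ of $\cG_X$ lie in $\check T$. By Corollary \ref{lifts}, the coset $\check A_X\cdot2\rho_L(q^{1/2})$ is contained in the union of the Weyl translates of $S\cdot h(q^{1/2})$. Both cosets are irreducible and have the same dimension. Hence, for some $w$ in the Weyl group,
\begin{equation}\label{cosets}
w\big(\check A_X\cdot2\rho_L(q^{1/2})\big)=S\cdot h(q^{1/2}).
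\end{equation}
Taking logarithms of absolute values gives
\[w(\mathfrak X\otimes\mathbb R+2\rho_L)=X_*(S)\otimes\mathbb R+h.\]
For a Weyl-invariant inner product, $2\rho_L$ is orthogonal to $\mathfrak X$. Likewise $h$ is orthogonal to $X_*(S)$, since it lies in the derived group of the centralizer of $S$. Therefore $w(2\rho_L)=h$. An $\mathfrak{sl}_2$-triple is determined up to conjugacy by its neutral element.
\end{proof}

\begin{proof}[Proof of Corollary \ref{centre}]
Let $J\subset G(F)$ be a compact open subgroup. By \eqref{per}, the space $\Per^0(\op{c-Ind}_J^{G(F)}\Lambda)$ is the space of finitely supported functions on $X(F)/J$. The action of $\mathfrak z_X$ on it commutes with the Hecke algebra and with change of $J$, by functoriality. This gives the action on $C_c^\infty(X(F))$. The assertion about $\mathfrak z_G$ follows from the first paragraph of this section.

Suppose that $G$ and $H$ are split. The ring $\mathcal O$ of class functions on $\cG_X$ is a domain. It is integral over the subring $\mathcal O'$ obtained by pulling back class functions on $\cG$ along $r$. By \eqref{cosets}, a non-zero element of $\mathcal O'$ acts by a non-zero scalar on the periods of some $\pi_s$. Since $\pi_s$ has a period which is non-zero on its spherical vector, this element does not annihilate $C_c^\infty(X(F))^K$. So the annihilator in $\mathcal O$ is an ideal which meets $\mathcal O'$ in zero, and hence is zero.
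\end{proof}

\section{A general remark}\label{secgeneral}

The assumption that $X$ is spherical served only to identify the closed orbit, in section \ref{secclosed}. The commutativity of $A$, Lemma \ref{tate}, and Propositions \ref{action} and \ref{fixed} hold with the same proofs for every connected reductive subgroup $H$. For any such subgroup, therefore, periods are sections of sheaves on the stack of pairs consisting of a parameter for $G$ and a point of $\op{Spec}A$ which it fixes. In the spherical case this is finer than Theorem \ref{main}, which is obtained from it by projecting to the closed orbit. It is the form of the statement suggested by \cite{BZSV}, where $\op{Spec}A$ is expected to be the Hamiltonian space dual to $T^*X$.

Functionals which transform by a character of $H(F)$ are also covered, provided that the character is pulled back from the $F$-points of the maximal torus quotient $H^{\rm ab}$. One applies the results to $H$ embedded diagonally in $G\times H^{\rm ab}$.

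On the other hand, we have used throughout that $\Gr_H$ is ind-proper. For this reason we reach the Shalika model only through linear periods, and the general non-reductive subgroups considered in \cite{S1} are not treated here. For reductive $H$, what separates Corollary \ref{packets} from a complete multiplicity formula is Fargues' conjecture and the determination of the representations $\fM_{\varphi_0}$.

\end{document}
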